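\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fl}{\mathfrak l}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the Selmer ranks of the family of symmetric powers of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
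Mazur has asked whether the symmetric power $L$-functions of a fixed elliptic curve can have infinitely many central zeros. Here we study the arithmetic form of this question for curves without complex multiplication. We prove that a positive proportion of all elliptic curves over $\Q$ have infinitely many quadratic twists for which the $2$-adic Bloch--Kato Selmer group of the $n$th symmetric power is zero for every $n\equiv 7\bmod 8$ and one-dimensional for every $n\equiv 3\bmod 8$. These are the smallest dimensions compatible with the signs of the functional equations, and the twist does not depend on $n$. The proof is a $2$-descent which treats all these powers at once. The corresponding statement about $L$-values remains conditional on the Bloch--Kato conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In a family of $L$-functions one expects the order of vanishing at the central point to be, as a rule, as small as the functional equation allows. A particularly thin family is formed by the symmetric powers of a single elliptic curve $E/\Q$. Conrey and Snaith \cite{CS} record a question of Mazur: does $L(1/2,\Sym^nE)$ vanish for at most finitely many $n$? The sign of the functional equation forces many of these values to vanish, so the question concerns the remaining ones. For odd $n$ the conjecture of Bloch and Kato \cite{BK} equates the order of vanishing with the dimension of a Selmer group. Thus the question has an arithmetic form: are the Selmer groups of the odd symmetric powers eventually as small as the signs permit?

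When $E$ has complex multiplication the symmetric powers break up into Hecke characters. Greenberg \cite{Gr} proved that only finitely many odd powers of the Hecke character have an even functional equation and a central zero, and Rodriguez-Villegas and Zagier \cite{RVZ} showed that there are none for the curve of conductor $49$. This is the family whose statistics are studied in \cite{CS}, where the case without complex multiplication is left open.

In that case the $L$-functions are automorphic by Newton and Thorne \cite{NT}, but they are primitive of degree $n+1$, and much less is known. There are computations by Buhler, Schoen and Top \cite{BST} for $n=3$ and by Martin and Watkins \cite{MW} for higher powers, and there are heuristics of Watkins \cite{Wat}. Liu, Tian, Xiao, Zhang and Zhu \cite{LTXZZ} and Peng \cite{Pe} obtain the vanishing of Selmer groups built from symmetric powers, under the hypothesis that a central value is not zero. Selmer groups in the twists of one fixed Galois module have been studied by Mazur and Rubin \cite{MR} and by Smith \cite{Sm}. We know of no published result which determines the central Selmer rank of infinitely many symmetric powers of one curve without complex multiplication.

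We prove such a result for a positive proportion of all elliptic curves, up to quadratic twist. Suppose that $E$ is semistable, with negative discriminant, no rational point of order $2$, and $j$-invariant congruent to $9$ modulo $16$. Then $E$ has infinitely many quadratic twists for which the $2$-adic Selmer rank of $\Sym^n$ is $0$ for all $n\equiv7\bmod 8$, where the sign is $+1$, and is $1$ for all $n\equiv 3\bmod 8$, where the sign is $-1$. This is Theorem \ref{theo:main}. For these curves it settles the arithmetic form of Mazur's question for half of the odd powers, with no exceptional $n$. We do not treat $n\equiv1\bmod 4$, and we do not prove that the $L$-values themselves are nonzero; see Section \ref{sec:conclusion}.

The main difficulty is that a twist can be made to satisfy only finitely many conditions, while there are infinitely many Selmer groups. For $n=4r+3$, Steinberg's tensor product decomposition gives
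\[
\Sym^nE[2]=E[2]\otimes E[2]\otimes\Sym^rE[2].
\]
For a suitable twist the local conditions at odd primes are those of an ordinary $2$-descent over $\Q(E[2])$, so the global classes for all $n$ are described by one finite piece of data. The condition at $2$ says, roughly, that two binary forms of degree $r$ vanish to order greater than $r/2$ at a certain point of $\mathbb P^1$. We arrange that, for a global class, the second form is obtained from the first by interchanging the variables. A form of degree $r$ which vanishes to order greater than $r/2$ at two points is zero, whatever $r$ may be.

To arrange this we twist by primes chosen with the Chebotarev theorem, as Mazur and Rubin \cite{MR} do, and we use the quadratic forms of Poonen and Rains \cite{PR} in the manner of Klagsbrun, Mazur and Rubin \cite{KMR}. Here it is not enough to make a $2$-Selmer group small. We have to prescribe its image at the primes above $2$ exactly.

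\subsection{Background to symmetric powers}

Let $A/\Q$ be an elliptic curve with $2$-adic Tate module $T$, and let $\epsilon$ be the $2$-adic cyclotomic character. For $n=2m+1$ put
\begin{equation}
T_n=\Sym^nT\otimes\epsilon^{-m},\qquad W_n=W_n(A)=T_n\otimes\Q_2 .
\end{equation}
We think of $T_n$ as a module of binary forms of degree $n$. The space $W_n$ has a symplectic pairing with values in $\Q_2(1)$. The Selmer group $H^1_f(\Q,W_n)$ consists of the classes in $H^1(\Q,W_n)$ which are unramified at odd primes and crystalline at $2$. The Bloch--Kato conjecture predicts, in the analytic normalization, that
\begin{equation}\label{eq:BK}
\ord_{s=1/2}L(s,\Sym^nA)=\dim H^1_f(\Q,W_n).
\end{equation}

Throughout the paper $E/\Q$ is a semistable curve, with minimal discriminant $\Delta$, such that
\begin{equation}\label{eq:hyp}
\Delta<0,\qquad E(\Q)[2]=0,\qquad j(E)\in 9+16\Z_2 .
\end{equation}
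Such a curve has no complex multiplication and has good ordinary reduction at $2$. An example is $Y^2+XY=X^3+23$, for which $1/j=\Delta=-19\cdot23\cdot523$.

We call a quadratic twist $A$ of $E$ \emph{admissible} if
\begin{enumerate}
\item[(i)] $A$ has good reduction at $2$, with four points over $\F_2$;
\item[(ii)] $A$ has nonsplit multiplicative reduction at $\ell$ whenever $\ord_\ell\Delta$ is odd;
\item[(iii)] $A$ has additive reduction at $\ell$ whenever $\ord_\ell\Delta$ is even and positive.
\end{enumerate}
Each condition can be met by a local twist, so admissible twists exist. They are all isomorphic over $\Q_2$.

The sign $w_n(A)$ of the functional equation is a product of local signs; see \cite{DMW}. Let $A$ be admissible and $n=4r+3$. Good and nonsplit multiplicative primes contribute $+1$. At an additive prime $A$ is the twist of a semistable curve by a ramified quadratic character $\chi$, and the contribution is $\chi(-1)^{(n+1)/2}=1$. The real place contributes $i^2i^4\cdots i^{n+1}$. Thus
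\begin{equation}\label{eq:sign}
w_n(A)=(-1)^{r+1}.
\end{equation}

\section{Selmer ranks at the central point}

\begin{theorem}\label{theo:main}
Let $E/\Q$ be a semistable elliptic curve satisfying \eqref{eq:hyp}. For large $X$ there are $\gg_E X/\log X$ squarefree integers $d$ with $|d|\le X$ such that the twist $A=E^{(d)}$ satisfies
\begin{equation}
\dim H^1_f(\Q,W_n(A))=\frac{1-w_n(A)}2=
\begin{cases}0&\text{if } n\equiv7\bmod 8,\\ 1&\text{if } n\equiv 3\bmod 8,\end{cases}
\end{equation}
simultaneously for all positive $n\equiv3\bmod4$.
\end{theorem}

\begin{corollary}
The conclusion of Theorem \ref{theo:main} holds for a positive proportion of all elliptic curves over $\Q$, ordered by height.
\end{corollary}

Indeed, write the curves as $Y^2=X^3+aX+b$. The conditions at $2$, $3$ and $\infty$ are open, and the example above shows that they are not empty. At $p\ge5$ it suffices that $p\nmid\gcd(a,b)$, and the usual sieve for coprimality leaves a positive proportion. The curves with a rational point of order $2$ have density zero.

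In the rest of this section we set up a $2$-descent and state the property of the twist that we need. Section \ref{sec:descent} deduces Theorem \ref{theo:main} from this property, and Section \ref{sec:twist} constructs the twists.

\subsection{Notation}

Let $V=E[2]$, which we identify with the $2$-torsion of every twist. Put $M=\Q(V)$ and $K=\Q(\sqrt\Delta)$, and let $F$ be a cubic subfield of $M$. By \eqref{eq:hyp}, $\Gamma=\Gal(M/\Q)=\GL(V)\cong S_3$, and complex conjugation is a transposition. The indecomposable projective $\F_2[\Gamma]$-modules are $V$ and $P=\F_2[\Gal(K/\Q)]$. The module $V\otimes U$ is projective for every $\F_2[\Gamma]$-module $U$. Hence it has no higher cohomology for any subgroup of $\Gamma$. In particular the real place imposes no condition in our descent.

We write $[a]\in H^1(k,\F_2)$ for the class of $a\in k^\times$, and $(a,b)\in\F_2$ for the Hilbert symbol of $\Q_2$. If $A$ is admissible, then $A'$ denotes its twist by $-1$, and $\delta$ is the Kummer map of $A'$ with values in $H^1(\,\cdot\,,V)$. For a rational point $v$ of order $2$, twisting by $a$ replaces $\delta v$ by $\delta v+[a]v$.

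A \emph{Lagrangian} in a quadratic space over $\F_2$ is a subspace which equals its orthogonal complement and on which the quadratic form vanishes. We use the following facts from \cite[\S4]{PR} and \cite[Lemma 5.2]{KMR}. For each place $v$ of a number field $k$ there is a quadratic form $Q_v$ on $H^1(k_v,V)$ whose bilinear form is the Tate pairing $\langle\ ,\ \rangle$. The Kummer image of every quadratic twist of $E$ over $k_v$ is a Lagrangian. Finally, $\sum_vQ_v(z)=0$ for all $z\in H^1(k,V)$.

\subsection{The prime $2$}

Fix an embedding $\overline\Q\subset\overline\Q_2$.

\begin{lemma}\label{lem:two}
Let $A$ be admissible. There is a basis $x,y$ of $T$ such that $G_{\Q_2}$ acts by
\begin{equation}\label{eq:action}
x\mapsto\epsilon\alpha^{-1}x,\qquad y\mapsto\alpha(y+2cx),
\end{equation}
where $\alpha$ is unramified, $\alpha\equiv1+4[5]\bmod 8$ and $c\equiv[5]\bmod2$. In particular $2$ splits completely in $M$.
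\end{lemma}

\begin{proof}
The reduction is ordinary, so the action is triangular with diagonal characters $\epsilon\alpha^{-1}$ and $\alpha$. By (i), $\alpha$ sends Frobenius to the unit root of $X^2+X+2$, which is $5$ modulo $8$. Since $c_6^2/\Delta=j-1728\equiv1\bmod 8$, the discriminant is a square in $\Q_2$. So the image of $G_{\Q_2}$ in $\Gamma$ consists of even permutations and fixes a point, and it is therefore trivial. This gives \eqref{eq:action} with $c$ integral.

Over $\Q_2$ the curve $A$ is a twist of $Y^2=X(X-1)(X-\rho)$, and by ordering the roots we may take $\rho\in2\Z_2$. From
\[
j=2^8\frac{(1-\rho+\rho^2)^3}{\rho^2(1-\rho)^2}
\]
we get $\rho=16\rho_0$ with $\rho_0^2\equiv9\bmod16$, so that $\rho_0\equiv\pm5\bmod 8$. The field $\Q_2(A[4])$ contains the square roots of the differences of the roots of the cubic, so it contains $\sqrt{-1}$ and $\sqrt\rho$, and hence $\sqrt5$. It is cut out by $[-1]$ and $c\bmod 2$. Thus $c\equiv[5]$ or $[-5]$. Replacing $y$ by $x+y$ adds $[-1]$ to $c$ modulo $2$.
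\end{proof}

We also write $x,y$ for the resulting basis of $V$. Let $s\in\Gamma$ be the transposition which interchanges $x$ and $y$, and let $u$ be the transposition which fixes $x$.

The space $H=H^1(\Q_2,V)$ consists of the classes $[a]x+[b]y$ and has dimension $6$. By Lemma \ref{lem:two},
\begin{equation}\label{eq:delta}
\delta x=0,\qquad \delta y=[5]x+[-1]y .
\end{equation}
The form $Q=Q_2$ vanishes on $\delta x+[a]x$ and on $\delta y+[a]y$ for all $a$. It follows that
\[
Q([a]x+[b]y)=(5a,b).
\]
Let $B$ be the line spanned by $\delta y$, and let $\cH=B^\perp/B$, a quadratic space of dimension $4$. Since $(5,5)=(5,-1)=0$, the unramified classes
\[
h_1=[5]x,\qquad h_2=[5]y
\]
lie in $B^\perp$ and span a Lagrangian $\cF$ of $\cH$. Choose a complementary Lagrangian with dual basis $h_1^*,h_2^*$. For a vector space $U$ we write the elements of $\cH\otimes U$ as
\[
(a_1,a_2;b_1,b_2)=h_1\otimes a_1+h_2\otimes a_2+h_1^*\otimes b_1+h_2^*\otimes b_2 .
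\]

\subsection{The odd primes}

\begin{lemma}\label{lem:odd}
Let $A$ be admissible and let $\fl$ be a prime of $M$ above an odd prime $\ell$.
\begin{enumerate}
\item[(a)] If $A$ has bad reduction at $\ell$, then $A'(M_\fl)[2^\infty]=V$.
\item[(b)] If $\Q_\ell\subset k\subset M_\fl$, then a class in $H^1(k,V)$ lies in $\delta A'(k)$ if and only if its restriction lies in $\delta A'(M_\fl)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) It suffices to show that the group has order at most $4$. If $A$ is additive at $\ell$, then $\ord_\ell\Delta$ is even and $M_\fl/\Q_\ell$ is unramified. So $A'$ remains additive, and its $2$-power torsion embeds in a component group of order at most $4$. Otherwise $\ord_\ell\Delta$ is odd and $M_\fl=\Q_\ell(\sqrt\Delta)$. By (ii), $A'$ is split exactly when $\ell\equiv3\bmod4$. Over $M_\fl$ the number of nonsingular points of the reduction and the Tamagawa number are $\ell-1$ and $2\ord_\ell\Delta$ in the split case, and $\ell+1$ and $2$ in the nonsplit case. Each is twice an odd number.

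(b) At a good prime both conditions say that the class is unramified. At a bad prime, restriction is injective, and by (a) it embeds the classes satisfying the second condition in $(A'(M_\fl)/2)^{G_k}=A'(k)[2]$. This group has the same order as $A'(k)/2$.
\end{proof}

\subsection{The descent groups}

Let $A$ be admissible and let $U$ be a finite $\F_2[\Gamma]$-module. For odd $\ell$, let $\cK_\ell(U)$ be the group of classes in $H^1(\Q_\ell,V\otimes U)$ whose restriction to $M_\fl$ lies in $\delta A'(M_\fl)\otimes U$. At $2$ we have $H^1(\Q_2,V\otimes U)=H\otimes U$. Define
\[
R(U)=\{z\in H^1(\Q,V\otimes U):\ z_2\in B^\perp\otimes U,\ \ z_\ell\in\cK_\ell(U)\text{ for all odd }\ell\}.
\]
Let $S(U)$ and $\cL(U)$ be the kernel and the image of $R(U)\to\cH\otimes U$. These are additive functors of $U$.

The permutation modules $\F_2$, $P$ and $\F_2^3=\F_2\oplus V$ correspond under Shapiro's lemma to the fields $\Q$, $K$ and $F$. By Lemma \ref{lem:odd}(b), $\cK_\ell(U)$ then corresponds to the sum of the Kummer images of $A'$ at the primes above $\ell$. The decomposition of $\F_2^3$ is orthogonal for the dot product, which restricts to the Weil pairing on $V$. So for $U=\F_2$, $P$ or $V$ we obtain quadratic forms on the groups $H^1(\Q_v,V\otimes U)$ which sum to zero on global classes, and for which the $\cK_\ell(U)$ are Lagrangians. On $\cH\otimes U$ the form is
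\begin{equation}\label{eq:Q}
Q(a_1,a_2;b_1,b_2)=a_1\cdot b_1+a_2\cdot b_2 .
\end{equation}
The local conditions defining $R(U)$ and $S(U)$ are dual to each other. By Poitou--Tate duality and the sum formula for $Q$, the space $\cL(U)$ is a Lagrangian for these three modules.

For $\lambda\in\F_2[\Gamma]$ put
\[
\cT_\lambda(U)=\{(\lambda b_2,\lambda b_1;b_1,b_2):\ b_1,b_2\in U\}.
\]

\begin{theorem}\label{theo:twist}
There is an element $\lambda\in s+\F_2[u]$, and there are $\gg_E X/\log X$ admissible twists $E^{(d)}$ with $d$ squarefree and $|d|\le X$, such that
\begin{equation}\label{eq:good}
\dim S(U)=\dim H^0(\Q,V\otimes U),\qquad \cL(U)=\cT_\lambda(U)
\end{equation}
for every finite projective $\F_2[\Gamma]$-module $U$.
\end{theorem}

\section{Descent on the symmetric powers}\label{sec:descent}

In this section $A$ is an admissible twist satisfying \eqref{eq:good}, and $n=2m+1=4r+3$. We show that $H^1_f(\Q,W_n)$ has the dimension stated in Theorem \ref{theo:main}. Let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $2$, $\infty$ and the bad primes of $A$.

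Put $U=\Sym^mV$. The map $v\otimes f\mapsto vf^2$ is linear over $\F_2$ and is a bijection on monomials. It gives isomorphisms of $\Gamma$-modules
\begin{equation}\label{eq:steinberg}
T_n/2=V\otimes U,\qquad U=V\otimes\Sym^rV .
\end{equation}
In particular $U$ is projective. Let $e=x\,\partial/\partial y$, acting on $U$. In the second decomposition $e$ acts only on the factor $V$, and $e^2=0$. A bar will denote reduction modulo $2$.

\subsection{The local conditions}

\begin{lemma}\label{lem:oddn}
If $z\in H^1(G_\Sigma,T_n)$, then $\bar z_\ell\in\cK_\ell(U)$ for every odd $\ell$.
\end{lemma}

\begin{proof}
At a good prime the class is unramified. Let $\ell$ be bad. The group $G_M$ acts trivially on $T/2$, so it fixes the square of any form modulo $4$. Since $m$ is odd, $\epsilon^{-m}$ is congruent modulo $4$ to the character of $\Q(\sqrt{-1})$. Hence, as a $G_M$-module,
\[
T_n/4=\bigoplus_f A'[4]\,f^2,
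\]
where $f$ runs over the monomials of degree $m$. By Lemma \ref{lem:odd}(a), $H^0(M_\fl,W_n/T_n)$ is killed by $2$. So $H^0(M_\fl,W_n)=0$, and then $H^1(M_\fl,W_n)=0$ by self-duality and the Euler characteristic formula. Every class in $H^1(M_\fl,T_n)$ therefore has the form $g\mapsto(gv-v)/2$ with $v\in T_n$. Its reduction lies in $\delta(V)\otimes U$.
\end{proof}

At $2$ we have to work modulo $8$. For $0\le k\le m+1$ let $T_n^k$ be the span of the monomials $x^ay^b$ with $b<2k$, and put $W_n^k=T_n^k\otimes\Q_2$. These submodules are stable under $G_{\Q_2}$. We have $T_n^k/2=V\otimes U^k$, where $U^k$ is spanned by the monomials of degree less than $k$ in $y$. The operator $e$ preserves $U^k$.

The diagonal characters $\epsilon^{a-m}\alpha^{b-a}$ of $W_n$ are different from $1$ and $\epsilon$. So every subquotient $W$ of $W_n$ has $H^0(\Q_2,W)=H^2(\Q_2,W)=0$ and $\dim H^1(\Q_2,W)=\dim W$. By \cite[Corollary 3.8.4]{BK}, the dimension of $H^1_f(\Q_2,W)$ is the number of its diagonal characters with $a>m$. It follows that
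\begin{equation}\label{eq:Hf}
H^1_f(\Q_2,W_n)=\ker\big(H^1(\Q_2,W_n)\to H^1(\Q_2,W_n/W_n^{r+1})\big).
\end{equation}

\begin{lemma}\label{lem:twon}
Let $k'<k$ be even, let $N=T_n^k/T_n^{k'}$ and $U'=U^k/U^{k'}$, and let $z\in H^1(\Q_2,N)$. Then $\bar z\in B^\perp\otimes U'$, and its class $(a_1,a_2;b_1,b_2)$ satisfies $b_1=eb_2$. Put
\[
\pi(z)=(b_2,\ a_2+ea_1)\in U'\oplus U'.
\]
Then $\pi(z)=0$ if and only if $z$ is divisible by $2$ modulo torsion.

Moreover, suppose that $k'\le i\le k$ and that $z$ has torsion image in $H^1(\Q_2,T_n^k/T_n^i)$. Then $z$ is the sum of a torsion class and a class from $H^1(\Q_2,T_n^i/T_n^{k'})$, and both coordinates of $\pi(z)$ lie in $U^i/U^{k'}$.
\end{lemma}

\begin{proof}
We first write down the torsion classes. By \eqref{eq:action}, an element $g\in G_{\Q_2}$ sends $v=x^ay^b$ to
\begin{equation}\label{eq:expand}
\epsilon^{a-m}\alpha^{b-a}\Big(x^ay^b+2bc\,x^{a+1}y^{b-1}+4\tbinom b2c^2x^{a+2}y^{b-2}\Big)\pmod 8 .
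\end{equation}
If $b$ is odd, write $v=yf^2$. The scalar in front is $\epsilon$ modulo $4$, so the cocycle $\xi_v(g)=(gv-v)/2$ reduces to $\delta y\otimes f$. If $b$ is even, write $v=xf^2$. Now $a-m$ is even and $b-a$ is odd, so the scalar is $1+4[5]$ modulo $8$. Also $\binom b2\equiv b/2\bmod 2$, and $b/2$ is the exponent of $y$ in $f$. So $\xi_v(g)=(gv-v)/4$ is integral and reduces to
\[
h_1\otimes f+(h_1+h_2)\otimes ef .
\]

In any quotient of two terms of the filtration, the classes $\xi_v$ attached to its monomials have independent reductions, and their number is the rank. The torsion subgroup of $H^1$ needs no more generators than this, since it is $H^0$ with coefficients tensored with $\Q_2/\Z_2$. So the $\xi_v$ generate it. In particular, torsion surjects onto torsion when we pass to a further quotient. Replacing $f$ by $(1+e)f$, we find that the torsion of $H^1(\Q_2,N)$ reduces to
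\[
C=B\otimes U'+\{h_1\otimes f+h_2\otimes ef:\ f\in U'\}.
\]

Next, $G_{\Q_2}$ fixes $x^4$ and $y^4$ modulo $8$, and $\epsilon^2\equiv1\bmod 8$. Since $k$ and $k'$ are even, $N/8$ is a direct sum of modules $(T_3/8)\,p^4$, where $p$ runs over certain monomials of degree $r$. The lattice $T_3$ has a perfect pairing with values in $\Z_2(1)$, because the binomial coefficients $\binom3a$ are odd. The orthogonal sum of these pairings is a perfect $G_{\Q_2}$-equivariant pairing on $N/8$. Modulo $2$ it is the Weil pairing on $V$ tensored with a sum of Weil pairings on $U'=\bigoplus_pVp^2$, and $e$ is self-adjoint for the latter.

Since $4\xi_v=0$, the cup product of $z$ and $\xi_v$ in $\Z/8$ is even. Thus $\bar z$ is orthogonal to $C$, which says that $\bar z\in B^\perp\otimes U'$ and $b_1=eb_2$. On $C^\perp$ the kernel of $(b_2,a_2+ea_1)$ is $C$. As $H^1(\Q_2,N)/2$ injects into $H^1(\Q_2,N/2)$, this proves the statement about the kernel of $\pi$.

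For the last assertion, the surjectivity on torsion lets us subtract a torsion class from $z$ so that its image in $H^1(\Q_2,T_n^k/T_n^i)$ is zero. This does not change $\pi(z)$, and all four coordinates of the new class lie in $U^i/U^{k'}$.
\end{proof}

\subsection{The upper bound}

Let $\iota$ be the involution $1\otimes s$ of $U=V\otimes\Sym^rV$. Explicitly,
\begin{equation}\label{eq:iota}
\iota(v\,x^{2i}y^{2j})=v\,x^{2j}y^{2i}\qquad(v\in V,\ i+j=r).
\end{equation}

\begin{lemma}\label{lem:graph}
Let $Y$ be the quotient of $H^1(G_\Sigma,T_n)$ by its torsion subgroup. Localization at $2$ followed by $\pi$ embeds $Y/2Y$ in $\{(b,\iota b):b\in U\}$.
\end{lemma}

\begin{proof}
On $V$ we have $ue=eu$ and $se+es=1$. The group $\Gamma$ acts diagonally on $V\otimes\Sym^rV$, while $e$ acts on the first factor. Since $\lambda\in s+\F_2[u]$, we get
\begin{equation}
\lambda e+e\lambda=\iota\quad\text{on }U.
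\end{equation}
Let $z\in H^1(G_\Sigma,T_n)$. By Lemmas \ref{lem:oddn} and \ref{lem:twon}, $\bar z\in R(U)$. By \eqref{eq:good} and Lemma \ref{lem:twon}, its class in $\cH\otimes U$ is $(\lambda b,\lambda eb;eb,b)$ for some $b\in U$. Hence $\pi(z)=(b,\iota b)$, and $\pi(z)=0$ if and only if $\bar z\in S(U)$.

The group $H^1(G_\Sigma,T_n)/2$ injects into $H^1(\Q,V\otimes U)$. The torsion subgroup of $H^1(G_\Sigma,T_n)$ is $H^0(\Q,W_n/T_n)$, so its reduction has dimension $\dim H^0(\Q,V\otimes U)$. It is killed by $\pi$, and so by \eqref{eq:good} its reduction is all of $S(U)$. This proves the injectivity.
\end{proof}

The lattice $Y\cap H^1_f(\Q,W_n)$ is primitive in $Y$. By \eqref{eq:Hf} and Lemma \ref{lem:twon}, its image under $\pi$ lies in $U^{r+1}\oplus U^{r+1}$. Therefore
\begin{equation}
\dim H^1_f(\Q,W_n)\le\dim\big(U^{r+1}\cap\iota U^{r+1}\big).
\end{equation}
The involution $\iota$ permutes the monomials. In \eqref{eq:iota}, with $v=x$ or $y$, both sides have degree at most $r$ in $y$ only when $v=x$ and $i=j=r/2$. So the Selmer group is zero when $r$ is odd, and it has dimension at most $1$ when $r$ is even.

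\subsection{The lower bound}

Let $r$ be even. We construct a nonzero Selmer class. Put $N=T_n^{r+2}/T_n^r$, and identify $U^{r+2}/U^r$ with $U'=V(xy)^r$. The pairing on $W_n$ pairs $x^ay^b$ with $x^by^a$ to give $\pm\binom na^{-1}$. So $W_n^r$ is the orthogonal complement of $W_n^{r+2}$. After scaling, the induced pairing on $N$ is perfect, because
\[
\binom n{2r}\Big/\binom n{2r+1}=\frac{2r+1}{2r+3}
\]
is a unit. Hence $\Lambda=H^1(\Q_2,N)/\text{torsion}$ is a unimodular lattice of rank $4$. It is even, since the pairing on $H^1(\Q_2,N/2)=H\otimes V$ is alternating. Lemma \ref{lem:twon} identifies $\Lambda/2\Lambda$ with $U'\oplus U'$.

Let $\Lambda_f\subset\Lambda$ consist of the classes which come rationally from $W_n^{r+1}/W_n^r$. This is a primitive isotropic sublattice of rank $2$. By Lemma \ref{lem:twon} its reduction consists of the pairs of multiples of $x(xy)^r$.

Let $Y_1\subset Y$ be the kernel of the map to $H^1(\Q_2,W_n/W_n^{r+2})$. This last space has dimension $2r$, while $Y$ has rank at least $2r+2$ by the global Euler characteristic formula. So $Y_1$ has rank at least $2$. Lemma \ref{lem:twon} gives a map $Y_1\to\Lambda$, and the image is isotropic by global reciprocity. For $z\in Y_1$ we have $\pi(z)=(b,\iota b)$ with
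\[
b\in U^{r+2}\cap\iota U^{r+2}=U',
\]
and $\iota$ is the identity on $U'$. By Lemma \ref{lem:graph}, $Y_1/2Y_1$ embeds in the diagonal of $U'\oplus U'$. Thus $Y_1$ is a primitive isotropic sublattice of $\Lambda$ of rank $2$. Its reduction is the diagonal, which meets the reduction of $\Lambda_f$ in a line.

An even unimodular lattice of rank $4$ containing an isotropic plane is isomorphic to the lattice of $2\times2$ matrices over $\Z_2$, with the determinant as quadratic form. Its primitive isotropic planes are of two kinds, given by prescribing the image or the kernel. Two planes of the same kind have reductions which meet in dimension $0$ or $2$. So $Y_1$ and $\Lambda_f$ are of different kinds, and $Y_1\cap\Lambda_f\ne0$. By \eqref{eq:Hf}, and since $H^1(\Q_\ell,W_n)=0$ at the odd bad primes, a nonzero element of this intersection is a nonzero Selmer class.

Together with \eqref{eq:sign}, this shows that Theorem \ref{theo:twist} implies Theorem \ref{theo:main}.

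\section{Choosing the twist}\label{sec:twist}

We now prove Theorem \ref{theo:twist}. By additivity it suffices to obtain \eqref{eq:good} for $U=P$ and $U=V$. We treat $P$ using primes whose Frobenius has order two in $\Gamma$. We then treat $V$ using primes whose Frobenius has order three, which have no effect on $P$.

\subsection{Parity}

For three Lagrangians in the $8$-dimensional space $\cH\otimes V$, the dimensions of the three pairwise intersections have even sum \cite[Proposition 2.4]{KMR}. So meeting in even dimension is an equivalence relation. We call a Lagrangian \emph{even} if it is equivalent to $\cF\otimes V$. By \eqref{eq:Q}, $\cT_\lambda(V)$ is a Lagrangian for $\lambda\in s+\F_2[u]$, since $1$, $s$ and $u$ are self-adjoint. It is even, since it meets $\cF\otimes V$ in zero.

\begin{lemma}\label{lem:parity}
If $A$ is admissible and $\dim S(V)=1$, then $\cL(V)$ is even.
\end{lemma}

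\begin{proof}
We first show that $A'$ has the same root number over $F$ as over $\Q$. The local root number is $-1$ at infinite places and split multiplicative primes, and $+1$ at good and nonsplit multiplicative primes. For a ramified twist of a semistable curve, with residue field of odd order $q$, it is $(-1)^{(q-1)/2}$; see \cite{Ro}.

We compare the contributions of $F$ and $\Q$ above each place of $\Q$. At infinity the ratio is $-1$, since $F$ has two infinite places. At a good prime it is $1$. At an additive prime it is also $1$, since $F$ is unramified there and has odd degree. If $\ord_\ell\Delta$ is odd, then $F\otimes\Q_\ell=\Q_\ell\times\Q_\ell(\sqrt\Delta)$, and the ratio is $-1$ exactly when $\ell\equiv3\bmod4$. The squarefree part of $\Delta$ is negative and congruent to $1$ modulo $8$, so the number of such $\ell$ is odd. The product of all the ratios is therefore $1$.

The parity of the $2^\infty$-Selmer corank is given by the root number for curves over $\Q$ \cite{Mo}, and for curves over a number field which have a rational $2$-isogeny \cite[Theorem 1.8]{DD}. So the coranks of $A'$ over $F$ and over $\Q$ have the same parity. As $A'(F)[2]$ has order $2$ and $A'(\Q)[2]=0$, the Cassels pairing shows that
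\[
\dim\Sel_2(A'/F)-\dim\Sel_2(A'/\Q)\quad\text{is odd.}
\]
Let $\cK=\delta A'(\Q_2)/B\subset\cH$. By the decomposition $\F_2^3=\F_2\oplus V$, this difference equals $\dim S(V)+\dim(\cL(V)\cap(\cK\otimes V))$. So $\cL(V)$ is equivalent to $\cK\otimes V$. The latter meets $\cF\otimes V$ in $(\cK\cap\cF)\otimes V$, and so it is even.
\end{proof}

\subsection{Primes of order two}

The Weil pairing identifies $V\otimes V$ with $\End V$. Let $\omega\in\Gamma$ have order $3$. Then
\[
\End V=\F_4\oplus V',
\]
where $\F_4=\F_2[\omega]\cong P$, and $V'\cong V$ consists of $0$ and the three transpositions.

Choose a homomorphism $\tau:\Gamma\to\GL(T)$ lifting the action on $V$, and write the action of $g\in G_\Q$ on $A'[4]$ as $(1+2t(g))\tau(g)$. Then $t$ is a cocycle with values in $\End V$. Over $M$ we have $tv=\delta v$ for $v\in V$, and therefore $t\in S(V)$. Taking determinants gives
\begin{equation}\label{eq:trace}
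\tr t=[-\Delta].
\end{equation}
Let $\beta$ be the component of $t$ in $H^1(\Q,V')$. By \eqref{eq:delta}, $t$ takes a nonzero nilpotent value on $G_{\Q_2}$, so $\beta\ne0$.

From now on we twist $A$ only by squarefree integers $D$ which are squares at $2$ and at every odd bad prime of $A$. This preserves admissibility, replaces $t$ by $t'=t+[D]$, and changes the local conditions only at the primes $q\mid D$. At such a prime the new condition for $U=V$ is
\begin{equation}\label{eq:new}
\{t'\theta:\ \theta\in(\End V)^{G_{\Q_q}}\}.
\end{equation}
Indeed, these classes satisfy the new condition, and $t'\theta$ takes the value $\theta$ on a generator of tame inertia, so they form a space of the right dimension. In particular, an unramified class satisfies the new condition at $q$ only if it is zero at $q$. The same is true for $U=\F_2$, where the new condition consists of the classes $\delta v+[D]v$ with $v\in V^{G_{\Q_q}}$.

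\begin{lemma}\label{lem:P}
There is an admissible twist and an element $\lambda\in s+\F_2[u]$ such that
\begin{equation}\label{eq:stepone}
R(V)\cap H^1(\Q,V')=0,\qquad S(P)=0,\qquad\cL(P)=\cT_\lambda(P).
\end{equation}
\end{lemma}

\begin{proof}
We choose primes as in \cite{MR}. Let $A$ be admissible, let $N_0$ be the product of its odd bad primes, and put $M_1=M(\mu_{8N_0})$. The commutator subgroup of $\Gal(M_1/\Q)$ has order $3$ and no fixed vector in $V$. So restriction to $M_1$ is injective on $H^1(\Q,V)$. Since $V$ is absolutely irreducible, independent classes take independent arbitrary values on $G_{M_1}$.

Let $z\in H^1(\Q,V)$ be nonzero, identify $V'$ with $V$, and let $\sigma$ be complex conjugation. We can choose $g\in G_{M_1}$ so that neither $z(g\sigma)$ nor $\beta(g\sigma)$ lies in $(\sigma-1)V$. By Chebotarev's theorem there is a prime $q\equiv-1\bmod 8N_0$, with Frobenius $\sigma$ in $\Gamma$, at which $z$ and $\beta$ are unramified and nonzero. We twist by $D=-q$.

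The invariants in \eqref{eq:new} are spanned by $1$ and $\sigma$. If $t'\theta$ lies in $H^1(\Q_q,V')$, then $\theta\in V'$, so that $\theta=0$ or $\sigma$. But the $\F_4$-component of $t'\sigma$ is $\beta\sigma$, which is not zero at $q$. Thus the twist replaces $R(V)\cap H^1(\Q,V')$ by the subgroup of its classes which vanish at $q$. Taking $z$ in this group and repeating, we make it zero. It remains zero under further twists of this kind.

Let $R_\cF(U)$ be the inverse image of $\cF\otimes U$ in $R(U)$. If $R_\cF(\F_2)\ne0$, take $z$ in it. A class in the new group $R_\cF(\F_2)$ is orthogonal to $z$ at every place other than $q$, and hence also at $q$. Since $z$ spans the unramified line at $q$, the class is unramified there, and so is zero there. Thus the new group is a proper subgroup of the old one. Repeating, we reach $R_\cF(\F_2)=0$.

It follows that $R_\cF(P)=0$. Otherwise this subgroup of $H^1(K,V)$ would contain a nonzero class fixed by $\Gal(K/\Q)$, which would descend to $R_\cF(\F_2)$. So $S(P)=0$, and the Lagrangian $\cL(P)$ is complementary to $\cF\otimes P$. It is stable under $\Gal(K/\Q)$, so it is given by equations $a_i=\sum_j\mu_{ij}b_j$ with $\mu_{ij}$ in the ring $P$.

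For $a,b\in P$ the dot product $a\cdot b$ is the coefficient of the identity in $ab$. By \eqref{eq:Q}, the coefficient of the identity in $\mu_{ii}$ vanishes. The augmentation $P\to\F_2$ maps $\cL(P)$ into the Lagrangian $\cL(\F_2)$, so the sum of the two coefficients of $\mu_{ii}$ vanishes too. Hence $\mu_{11}=\mu_{22}=0$, and then \eqref{eq:Q} gives $\mu_{12}=\mu_{21}$. The natural map $\F_2[u]\to P$ is bijective, so some $\lambda\in s+\F_2[u]$ acts on $P$ as $\mu_{12}$.
\end{proof}

\subsection{Primes of order three}

Assume \eqref{eq:stepone}, and write $R$, $S$, $\cL$ for $R(V)$, $S(V)$, $\cL(V)$. For $z\in H^1(\Q,\End V)$, the restriction to $K$ of its $\F_4$-component has the form
\[
[\bar\kappa]\,\omega+[\kappa]\,\omega^2,\qquad \kappa=\kappa(z)\in K^\times/K^{\times2},
\]
where the bar now denotes conjugation. By Shapiro's lemma $\kappa(z)$ determines this component, so $\kappa$ is injective on $R$. Put $\nu(z)=\kappa\bar\kappa$. This is the restriction of $\tr z$ to $K$. Thus $\nu(R)$ lies in the subgroup $\cN$ of $K^\times/K^{\times2}$ generated by $-1$, $2$ and the odd bad primes of $A$. By \eqref{eq:trace}, $\nu(t)=-1$, and this is not a square in $K$ because $K\subset\Q_2$.

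Let $\mathfrak q$ be a prime of $K$ which is inert in $M$ and lies above a good odd prime $q$. Then $q$ splits in $K$, and its Frobenius has order $3$. The modules $V'$ and $V\otimes P$ have no cohomology at $q$, and $H^1(\Q_q,\End V)=H^1(K_{\mathfrak q},\F_2)\otimes\F_4$. Let $\phi$ be the quadratic residue symbol at $\mathfrak q$, with values in $\F_2$. A class $z$ which is unramified at $q$ vanishes there if and only if $\phi(\nu(z))=\phi(\kappa(z))=0$. The pairing on $\F_4$ is the nonzero alternating one. So if $z'$ takes the value $a+b\omega$ on a generator of tame inertia, then
\begin{equation}\label{eq:pair}
\langle z,z'\rangle_q=a\,\phi(\nu(z))+b\,\phi(\kappa(z)).
\end{equation}
Since $M/K$ has odd degree, Chebotarev's theorem shows that every character of a finite subgroup of $K^\times/K^{\times2}$ is given by $\phi$ for a set of such primes of positive density.

By a \emph{move} we mean a twist by $q_1q_2$, where $q_1\ne q_2$ are such primes, whose symbols $\phi_1,\phi_2$ agree on $\cN$ and satisfy $\phi_i(-1)=1$. By quadratic reciprocity $q_1q_2$ is a square at $2$ and at the odd bad primes. A move preserves \eqref{eq:stepone}. We write $R'$, $S'$, $\cL'$ for the groups after a move.

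Let $z\in R$ and $z'\in R'$, and suppose that $z\in S$ or $z'\in S'$. Their local pairings vanish away from $q_1$ and $q_2$. If $z'$ has inertia value $a_i+b_i\omega$ at $q_i$, then reciprocity and \eqref{eq:pair} give
\begin{equation}\label{eq:recip}
(a_1+a_2)\phi_1(\nu(z))+b_1\phi_1(\kappa(z))+b_2\phi_2(\kappa(z))=0 .
\end{equation}

\begin{lemma}\label{lem:nu}
After finitely many moves $\nu$ is injective on $R$, and it remains so after all further moves.
\end{lemma}

\begin{proof}
Let $z'\in R'$ with $\nu(z')=1$. Its inertia values have trace zero, so $b_1=b_2=0$. Taking $z=t$ in \eqref{eq:recip} gives $a_1=a_2$. If $a_1=1$, then $z'+t'$ is unramified at $q_1$ and hence zero there. This is impossible, since $\nu(z'+t')=-1$. So $z'$ is unramified at both primes. It therefore vanishes at both and belongs to $R$.

Thus no move enlarges the kernel of $\nu$. If $z\neq0$ is in this kernel, then $\kappa(z)\ne1$. We can choose $\phi_1$ and $\phi_2$ to agree on $\cN$ and to take the value $1$ on both $\kappa(z)$ and $-1$. This move removes $z$.
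\end{proof}

We assume from now on that $\nu$ is injective on $R$. Then $\kappa(R)$ meets the image of $\Q^\times$ trivially, since the norm of a rational number is a square. Hence, given any linear forms $f_0,f_1,f_2$ on $R$ with $f_0(t)=1$, there is a move such that
\begin{equation}\label{eq:forms}
\phi_1\circ\nu=\phi_2\circ\nu=f_0,\qquad\phi_1\circ\kappa=f_1,\qquad\phi_2\circ\kappa=f_2\quad\text{on }R.
\end{equation}
The common kernel $R_0$ of the three forms is contained in $R'$. Suppose that the forms are independent, and let $z'\in S'$. Then \eqref{eq:recip} gives $a_1=a_2$ and $b_1=b_2=0$, so $z'+a_1t'$ is unramified at $q_1$ and $q_2$. It follows that
\begin{equation}\label{eq:strict}
S'=\F_2t'\oplus(S\cap R_0).
\end{equation}
We have $\dim R=\dim S+4$. If $\dim S\ge2$, we choose independent forms such that $f_0$ and $f_1$ are already independent on $S$, and then $\dim S'<\dim S$. So we may also assume that $S=\F_2t$.

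\begin{lemma}\label{lem:target}
Let $\cT\ne\cL$ be an even Lagrangian in $\cH\otimes V$. There is a prime $q_1$, and a set of primes $q_2$ of positive density, which give moves with $S'=\F_2t'$ and $\dim(\cL'\cap\cT)>\dim(\cL\cap\cT)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:parity}, $\cL\cap\cT$ has dimension $0$ or $2$. Lift it isomorphically to a subspace $R_1$ of the $5$-dimensional space $R$. Choose $\xi\in\cT$ outside $\cL$, and put $f_1(z)=\langle z,\xi\rangle_2$. This form is nonzero, and it vanishes on $R_1$ and on $t$. Complete it to independent forms $f_0,f_1,f_2$ which vanish on $R_1$, with $f_0(t)=1$. Every move satisfying \eqref{eq:forms} has $R_1\subset R'$, and has $S'=\F_2t'$ by \eqref{eq:strict}. It remains to arrange that $\xi\in\cL'$.

Choose $q_1$ in accordance with \eqref{eq:forms}. By \eqref{eq:pair}, the pairing of any $z\in R$ with a local class of inertia value $\omega$ at $q_1$ equals its pairing with $\xi$ at $2$. Poitou--Tate duality therefore gives a class $z^*\in H^1(\Q,\End V)$ which represents $\xi$ at $2$, has inertia value $\omega$ at $q_1$, and lies in $\cK_\ell(V)$ at all other odd primes.

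We require that $\phi_2$ agree with $\phi_1$ on $\cN$ and that $\phi_2(q_1)=0$. This determines the square class of $q_1q_2$ in $\Q_{q_1}$. So it determines $t'$ at $q_1$, and the new local condition there, before $q_2$ is chosen. At $q_1$ write $z^*=t'\omega+\eta$, where $\eta$ is unramified. The quadratic form vanishes on $z^*$ at every other place, so it vanishes at $q_1$. It also vanishes on $t'\omega$ and on $\eta$, and hence $\langle\eta,t'\omega\rangle_{q_1}=0$. The unramified classes with this property form a line, and this line is spanned by $t$ because $f_0(t)=1$ and $f_1(t)=0$. After adding $t$ to $z^*$ if necessary, we have $\eta=0$. Then $z^*$ satisfies the new condition at $q_1$.

The element $\nu(z^*)$ has odd valuation above $q_1$. Taking norms, we see that $\kappa(z^*)$ is independent of $\kappa(R)$ and the image of $\Q^\times$. So we may also require that $\phi_2\circ\kappa=f_2$ on $R$ and that $\phi_2(\kappa(z^*))=0$. A set of primes $q_2$ of positive density meets all these requirements.

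For such a prime, $z^*$ and $t'$ are orthogonal at every place other than $q_2$, and hence also at $q_2$. By \eqref{eq:pair} this says that $\phi_2(\nu(z^*))=0$. So $z^*$ vanishes at $q_2$. Thus $z^*\in R'$ and $\xi\in\cL'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:twist}]
Start with the twist and the element $\lambda$ of Lemma \ref{lem:P}, and make moves until $\nu$ is injective on $R$ and $S=\F_2t$. By Lemma \ref{lem:target}, further moves make $\cL$ equal to any even Lagrangian we please. We first make it equal to $\cT_{\lambda+1}(V)$ and then to $\cT_\lambda(V)$. The second stage takes at least one move, and the last prime in the last move ranges over a set of positive density. This gives $\gg_E X/\log X$ twists.

Since $H^0(\Q,V\otimes P)=0$ and $H^0(\Q,V\otimes V)=\F_2$, each of these twists satisfies \eqref{eq:good} for $U=P$ and $U=V$, and hence for every finite projective module.
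\end{proof}

\section{Conclusion}\label{sec:conclusion}

For infinitely many twists of a positive proportion of elliptic curves, we have shown that the $2$-adic Selmer ranks of the symmetric powers with $n\equiv3\bmod4$ are all as small as the signs allow. Under \eqref{eq:BK}, the $L$-functions of these twists are nonzero at the central point for $n\equiv7\bmod8$, and have a simple zero there for $n\equiv3\bmod 8$.

Several questions remain. (1) Prove that a central zero of $L(s,\Sym^nA)$ produces a nonzero class in $H^1_f(\Q,W_n)$. This alone would make the nonvanishing unconditional. For $n=1$ see \cite{OAI} and \cite{BT}. The theorems of Skinner and Urban \cite{SU} and of Wan \cite{Wan} in higher rank require a gap in the Hodge--Tate weights which $W_n$ does not have. (2) Treat the powers $n\equiv1\bmod4$. For these the module $U$ in \eqref{eq:steinberg} has no tensor factor $V$, and our argument does not apply. (3) Remove the condition on $j$ modulo $16$. It is what produces the operator $e$ in Lemma \ref{lem:twon}. (4) Decide whether Theorem \ref{theo:twist} holds for a positive proportion of the twists of $E$.

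\end{document}
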